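\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\Creg}{C^2_{\mathit{reg}}}
\newcommand{\ALCQIO}{\mathcal{ALCQIO}}
\newcommand{\LRe}{\mathcal{ALCQIO}_{b,Re}}
\newcommand{\ZOIQ}{\mathcal{ZOIQ}}
\newcommand{\Aut}{\mathfrak{A}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\bun}{\mathit{bun}}

\begin{document}

\title{Regular reachability in $\ALCQIO$ and two-variable logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subtitle{Optimal decision procedures for finite and arbitrary structures}
\institute{}
\maketitle

\begin{abstract}
We study $\Creg$, the two-variable fragment with counting extended by reachability along regular paths. Reachability conditions may share relations and may be nested and negated freely. The logic contains the shape analysis logic $\LRe$ of Kotek, \v{S}imkus, Veith and Zuleger, counting logic over any number of finite forests or successor relations, and the description logic $\ZOIQ$.

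We prove that finite satisfiability and unrestricted satisfiability in $\Creg$ are both NEXPTIME-complete. The two implication problems are therefore coNEXPTIME-complete. The proof rearranges a finite model until it is generated by a graph grammar of exponential size, and grows infinite models from finite seeds.
\end{abstract}

\section{Introduction}

\emph{Description logics} (\emph{DLs}) describe graph-shaped data by concepts and roles. Nominals, inverse roles and number restrictions are hard to handle together, because they tie the sizes of distant parts of a model to one another. The DL $\ALCQIO$ has all three and is NEXPTIME-complete~\cite{Tobies}. It cannot express reachability, which is needed both for pointer structures and for path expressions in ontologies. Adding general fixed points makes it undecidable~\cite{BP}.

Kotek, \v{S}imkus, Veith and Zuleger~\cite{KSVZ} added reachability assertions to $\ALCQIO$. They showed that finite satisfiability and finite non-implication in the resulting logic $\LRe$ are NEXPTIME-complete. Their assertions are top-level conjuncts over functional roles, and two assertions which share a role must have disjoint domains. They asked for a natural logic containing both $\LRe$ and the two-variable fragment with counting, $C^2$, over two forests.

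{\em Our contribution: }
We remove all of these restrictions at no cost in complexity. The logic $\Creg$ extends $C^2$ by an operator which asserts the existence of a path accepted by a given finite automaton. We show that its satisfiability problem is NEXPTIME-complete, over finite structures and over arbitrary ones. Finitely satisfiable sentences have models of doubly exponential size, a bound which is already optimal for $C^2$~\cite{GOR}.

{\em A logic for shared data structures and ontologies.}
$\Creg$ describes any number of lists and trees, even if they overlap in both cells and pointers. It also contains $\ZOIQ$, and hence propositional dynamic logic with converse, nominals and counting on atomic programs. Our theorem gives the exact complexity of these logics.

\paragraph{Related Work.}
The closest results come from two lines of research.

\emph{Description logics with path expressions.}
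Calvanese, Eiter and Ortiz~\cite{CEO} introduced $\ZOIQ$. They proved EXPTIME-completeness for the fragments which omit nominals, inverses or counting; see also~\cite{Bed}. Jung, Lutz and Zeume~\cite{JLZ} combined nominals, inverses and functionality with restricted uses of the Kleene star. They obtained NEXPTIME-completeness for one fragment and a 2NEXPTIME bound for a larger one. We know of no published decision procedure for full $\ZOIQ$, in either semantics.

\emph{Two-variable logic with forests and successors.}
$C^2$ is NEXPTIME-complete~\cite{PH}, and its finite satisfiability problem remains so with two forests~\cite{CW,CGPW}. Recently Je\.z, Michaliszyn and Witkowski~\cite{JMW} decided finite satisfiability of two-variable logic without counting over any number of successor relations. Their procedure uses doubly exponential space, and their bound on models is triply exponential. We improve both bounds. Michaliszyn and Witkowski~\cite{MW} treat successors of infinite orders of arbitrary order type. That semantics imposes no reachability and differs from ours.

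\emph{Borrowed techniques.}
Swapping edges between elements of equal type is the basic operation of~\cite{KSVZ}. Our passage from formulae to tiles adapts the star types of~\cite{PH} and the witness core and coloured profiles of~\cite{JMW}. Separating rare from recurring types in infinite models is also done in~\cite{MW}. Lemma~\ref{lem:exchange} is in the spirit of the rank-based approach to connectivity~\cite{BCKN}. Lemma~\ref{lem:few} combines a signed count of cycles, as in~\cite{JMW}, with the support argument of Eisenbrand and Shmonin~\cite{ES}. We also use Stallings foldings~\cite{Stallings}, the proof of the sunflower lemma~\cite{ER}, and an estimate modelled on Karger's contraction algorithm~\cite{Karger}. All of these arguments are given in full.

\section{The Formalism and Examples}

Vocabularies consist of unary and binary predicates. Structures are non-empty, and numbers are written in binary.

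\begin{definition}[Syntax of $\Creg$]
The formulae of $\Creg$ use only the variables $x$ and $y$. They are built from atoms, including equalities, by Boolean connectives, by the counting quantifiers $\exists^{\geq n}$ with $n\geq1$, and by the following rule. If $\Aut$ is a nondeterministic finite automaton whose transitions are labelled by formulae $\psi(x,y)$, then $\langle\Aut\rangle(x)$ and $\langle\Aut\rangle(y)$ are formulae with one free variable.
\end{definition}

\begin{definition}[Semantics of $\Creg$]
$\langle\Aut\rangle(a)$ holds if there are elements $a=a_0,\ldots,a_m$, $m\geq0$, and a word $\psi_1\cdots\psi_m$ accepted by $\Aut$ such that $\psi_j(a_{j-1},a_j)$ holds for all $j$. The other constructs have their usual meaning.
\end{definition}

\paragraph{Comment 1:}
We may write regular expressions for automata, and $\psi?$ for the label $x=y\land\psi(x)$. The quantifiers $\forall$, $\exists$, $\exists^{\leq n}$ and $\exists^{=n}$ are abbreviations. A nominal is a unary predicate with exactly one element.

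\subsection{Examples}

\paragraph{Reachability assertions.}
An assertion of~\cite{KSVZ} says that $B\subseteq A$ and that all of $A$ is reachable from $B$ inside $A$ by the roles in $S$. The second part reads
\[
\forall x\,\Big(A(x)\to\big\langle\big(A(y)\land\textstyle\bigvee_{s\in S}s(y,x)\big)^*\,;B?\big\rangle(x)\Big).
\]
The roles need not be functional. Several such sentences can be combined without any compatibility condition.

\paragraph{Forests and successor relations.}
A finite relation $E$ is a forest iff every element has at most one parent and satisfies $\langle E(y,x)^*;(\neg\exists y\,E(y,x))?\rangle$. A successor relation is a forest with one root in which every element has at most one child. The formula may prescribe how different forests overlap.

\paragraph{The logic $\ZOIQ$.}
In the standard translation, Boolean combinations of roles and their inverses become quantifier-free formulae, and number restrictions become counting quantifiers. A concept $\exists\rho.C$, with $\rho$ a regular expression with tests, becomes $\langle\rho;C?\rangle(x)$. Knowledge bases are thus translated in polynomial time.

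\section{Decision procedures for $\Creg$}

This section proves the following result.

\begin{theorem}\label{th:main}
\begin{enumerate}
\item Finite satisfiability and satisfiability in $\Creg$ are both NEXPTIME-complete. The same holds for $\ZOIQ$.
\item Finite implication and implication in $\Creg$ are coNEXPTIME-complete.
\item There is a polynomial $p$ such that every finitely satisfiable $\Creg$-sentence $\varphi$ has a model with at most $2^{2^{p(|\varphi|)}}$ elements.
\end{enumerate}
\end{theorem}

\paragraph{Outline of proof.}
We cut a model into \emph{tiles}, which are glued along edges. Each edge carries several paths at once, and the reachability conditions say that all paths terminate. The difficulty is that re-gluing an edge for the sake of one path may close a cycle in another.

A rank argument shows that any large set of edges of one colour can be permuted without creating a cycle, but it does not say how. From it we derive \emph{segments}, which can be cut out and inserted elsewhere. Segments are used twice: to show that a port can be glued to almost any partner (Section~\ref{se:segments}), and to replace forests by paths (Section~\ref{se:forests}).

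A finite model can then be assembled by repeated doubling from pieces with few open ports. A dimension argument keeps the number of different pieces small, which yields a grammar of exponential size (Section~\ref{se:finite}). Section~\ref{se:infinite} reduces the infinite case to the finite one.

\medskip
We fix a sentence $\varphi$. \emph{Exponential} means at most $2^{p(|\varphi|)}$ for some polynomial $p$ independent of $\varphi$. The number $k\geq1$ below is polynomial in $|\varphi|$.

\subsection{Tiles and the exchange of edges}

\begin{definition}[Systems]
A \emph{colour} has at most $k$ \emph{lanes}, each of them \emph{forward} or \emph{backward}. A \emph{port} has a colour and is either a \emph{tail} or a \emph{head}. It carries one \emph{end} of each lane of its colour. The end of a forward lane is an \emph{exit} on a tail and an \emph{entry} on a head. For backward lanes it is the other way round. A \emph{system} is a set of ports with a partial function from entries to exits, whose pairs are called \emph{wires}.
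\end{definition}

\begin{definition}[Gluings]
A \emph{partial gluing} is a matching between tails and heads of equal colour. Its pairs $e=(t_e,h_e)$ are \emph{edges}, and unmatched ports are \emph{open}. A \emph{gluing} has no open ports. For a lane $i$ of $e$, the \emph{node} $(e,i)$ consists of the two ends of $i$ on $t_e$ and $h_e$. A node $v$ is the \emph{successor} of $u$ if the entry of $u$ is wired to the exit of $v$. Paths follow successors, and $u$ \emph{leads to} $v$ if there is a path, possibly trivial, from $u$ to $v$.
\end{definition}

\begin{definition}[Tile problems]
A \emph{tile problem} is a list, of exponential size, of finite systems called \emph{tiles}. One tile is the \emph{core}, and the others have at most three ports. A \emph{solution} is a gluing of one copy of the core and at most countably many copies of the other tiles which has no infinite path, and in particular no cycle.
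\end{definition}

\begin{lemma}\label{lem:tiles}
A nondeterministic exponential-time procedure produces tile problems such that $\varphi$ is (finitely) satisfiable iff some output has a (finite) solution. A solution with $n$ tiles gives a model with at most $n$ plus exponentially many elements.
\end{lemma}

The proof is in Appendix~\ref{app:tiles}. Systems are finite unless stated otherwise. A system is \emph{solvable} if it has an acyclic gluing. We \emph{close} the edges of an acyclic partial gluing by deleting their ports and composing the wires through their nodes. The result is the \emph{residual} system.

A \emph{selection} chooses a set of lanes on every port. It is \emph{proper} if the wires map the selected entries bijectively onto the selected exits. A gluing \emph{matches} it if the two ports of each edge have the same set. The proper selections matched by a gluing correspond exactly to the sets of its cycles.

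\begin{lemma}[Exchange]\label{lem:exchange}
Let $D=3\cdot4^k$. Given $D$ edges of one colour in an acyclic gluing, some non-identical permutation of their heads yields an acyclic gluing.
\end{lemma}
\begin{proof}
Close all other edges. The gluings of the residual system are the permutations $\alpha\in S_D$. Let $f(\alpha)=1$ if $\alpha$ is acyclic and $f(\alpha)=0$ otherwise. Let $g_S(\alpha)$ indicate whether $\alpha$ matches the selection $S$. A gluing with $c$ cycles matches $2^c$ proper selections, so $f=\sum_{S\text{ proper}}g_S$ over $\mathbb F_2$.

For fixed $\beta$, the function $\alpha\mapsto g_S(\beta\alpha)$ is again of the form $g_{S'}$. Hence the translates of $f$ lie in a space of dimension at most $4^{kD}$. If $f$ vanished off the identity, its $D!$ translates would be independent. But $D!>(D/e)^D>4^{kD}$.\qed
\end{proof}

A system is \emph{reduced} if no wire has both ends on one port. It is \emph{injective} if no two wires have the same exit. A \emph{move} goes from the port of a wire's entry to the port of its exit. Two ports are \emph{near} if one is reached from the other in one or two moves. Closing an edge preserves injectivity. It keeps a system reduced if the two ports of the edge are not near.

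We obtain reduced systems by folding.

\begin{definition}[Folded tiles]
A \emph{folded tile} consists of a tile, whose lanes we call \emph{old}, and a linear order on its old ends. In addition its ports have new colours with new lanes, and the new ends are partitioned into \emph{blocks}. We require:
\begin{description}
\item[(F1)] The new colour of a port determines its old colour, the order of its old ends, and a map from old lanes onto new lanes. This map need not preserve directions.
\item[(F2)] A block contains at most one exit, and at most one end of each port. The new wires lead from the entries of a block to its exit, if it has one.
\item[(F3)] The two ends of an old wire are mapped into one block, and the entry is smaller than the exit.
\end{description}
\end{definition}

With its new wires a folded tile is reduced. There are exponentially many folded tiles with at most three ports. In a partial gluing of folded tiles, the \emph{block graph} has the blocks as vertices and the new nodes as edges. If the new nodes form no cycle, it is a forest by (F2).

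\begin{lemma}[Folding]\label{lem:fold}
\begin{enumerate}
\item The tiles of any solution, finite or not, can be folded so that there is no infinite path of new nodes, and every maximal old path ends in the root of its tree in the block graph.
\item If the new nodes of a partial gluing of folded tiles form no cycle, then neither do the old nodes.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:fold}.

\subsection{Labellings and segments}\label{se:segments}

\begin{definition}[Labellings]
A \emph{labelling} of an acyclic gluing maps its nodes to $\{1,\ldots,s\}$ so that labels do not decrease along paths. Some labels may be declared \emph{active}, and the nodes with a given active label must form one path. The \emph{refinement} is the system obtained by adding to the colour of each edge the labels of its nodes, and deleting the wires between different labels. A lane of a refined colour is \emph{active} if its label is.
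\end{definition}

An acyclic gluing of the refinement is also acyclic for the original wires. In such a gluing every active label is again one path, with the same length, the same first exit and the same last entry.

\begin{definition}[Segments]
Distinct edges $a,a'$ of the same refined colour form a \emph{segment} if there are pairwise disjoint paths $\pi_i$, one for each active lane $i$, such that $\pi_i$ runs from $(a,i)$ to $(a',i)$ if $i$ is forward, and from $(a',i)$ to $(a,i)$ if $i$ is backward.
\end{definition}

\begin{lemma}[Segments]\label{lem:segment}
There is a bound $B(\gamma,s)$, exponential whenever $\gamma$ and $s$ are, with the following property. Take an acyclic gluing of a reduced system with $\gamma$ colours, a labelling with $s$ labels, and a set $X$ of at least $B(\gamma,s)$ edges of one colour. Then some acyclic gluing of the refinement has a segment whose four ports belong to edges of $X$.
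\end{lemma}

We postpone the proof to Section~\ref{se:proof}. Let $a,a'$ be a segment. Let $b$ be another edge with the same original colour and the same active lanes, each of whose active nodes has a label of its own. The \emph{transfer} of the segment to $b$ replaces $a,a',b$ by
\[
(t_a,h_{a'}),\qquad(t_b,h_a),\qquad(t_{a'},h_b).
\]
For each active lane $i$, it contracts $\pi_i$ to one node and splices the removed part into $(b,i)$. We give the spliced nodes the label of $(b,i)$. Every active label is then still one path with the same first exit and last entry. At least one node has passed from the label of $(a,i)$ to that of $(b,i)$.

\begin{lemma}[Mixing]\label{lem:mix}
In a reduced, injective and solvable system with $\gamma$ colours, let $y$ be a head and $X$ a set of at least $B(\gamma,3k)$ tails of the same colour. Then some acyclic gluing joins $y$ to a tail in $X$.
\end{lemma}
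\begin{proof}
The claim is trivial if the colour has no lanes. Fix an acyclic gluing, let $b$ be the edge at $y$, and assume $t_b\notin X$. The nodes form disjoint paths. While there are more than $k$ of them, wire the last entry of one to the first exit of another which lies on a different port. This is possible since a port has at most $k$ ends. The system stays reduced, and it suffices to prove the claim for it.

Cut the paths into at most $3k$ subpaths so that each node of $b$ is a subpath, and use these as active labels. Apply Lemma~\ref{lem:segment} to the edges with tails in $X$. The edge $b$ is unchanged, since it has a refined colour of its own. Transfer the segment to $b$. All labels remain paths and are connected as before, so the gluing is acyclic. It contains $(t_{a'},y)$.\qed
\end{proof}

The \emph{imbalance} of a system is the largest difference, over all colours, between its numbers of tails and heads.

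\begin{lemma}[Closing]\label{lem:close}
Let the disjoint union $P\uplus R$ be reduced, injective and solvable, with $\gamma$ colours. Let $P$ have imbalance at most $I$. Then edges can be closed inside $P$ so that the union keeps these three properties and $P$ retains at most $W=\gamma\,(2B(\gamma,3k)+8k^2+I)$ ports.
\end{lemma}
\begin{proof}
Suppose $P$ has a head $y$ and at least $B(\gamma,3k)+4k^2$ tails of the same colour. By injectivity at most $4k^2$ ports are near $y$. By Lemma~\ref{lem:mix} we can glue $y$ to one of the remaining tails and keep solvability. Close this edge and repeat. The imbalance never changes, so the bound holds when the process stops.\qed
\end{proof}

\subsection{Reducing forests to paths}\label{se:forests}

\begin{lemma}\label{lem:forest}
A reduced solvable system with exponentially many colours has an acyclic gluing and a labelling, with exponentially many labels, whose refinement is injective.
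\end{lemma}
\begin{proof}
Let $\gamma$ be the number of colours. We use the exponential numbers
\begin{gather*}
H=k\gamma2^k(k!)^2+1,\qquad s=3H+7k+1,\qquad m=B(\gamma,s)+2H+5k,\\
m'=m(H+1)^kk!,\qquad L=2m'\gamma k\,(4k^2m')^k.
\end{gather*}
A \emph{levelling} of an acyclic gluing gives each node a level in $\{1,\ldots,H,\infty\}$. Levels must not increase along paths, and each finite level must be a path or empty. Choose a gluing $\sigma$ and a levelling whose vector $(n_1,\ldots,n_H)$ of level sizes is lexicographically largest.

We show that level $\infty$ contains no path with $L$ nodes. This suffices. Label a node of level $\infty$ by the number of nodes on a longest path ending in it, and a node of finite level $j$ by $L+H-j$. Then no node has two predecessors with its own label.

Suppose there is such a path. Then $n_j\geq L$ for all $j$. Otherwise we could follow the path as long as its levels are at least $j$, make these nodes the new level $j$, and move all other nodes of level at least $j$ to $\infty$.

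\emph{Step 1: homogeneous sets.}
For each $j\leq H$ we find a set $X$ of $m$ edges of one colour, a set $J$ of lanes, levels $(v_i)_{i\in J}$ and a linear order $\prec$ on the lanes such that:
\begin{enumerate}
\item[(a)] For $i\in J$, the nodes $(e,i)$ with $e\in X$ lie on one path and have level $v_i$. Some $v_i$ equals $j$.
\item[(b)] No node of an edge of $X$ leads to a node $(e',i)$, $i\notin J$, of another edge $e'\in X$.
\item[(c)] For $e\in X$, the node $(e,i)$ leads to $(e,i')$ only if $i\preceq i'$.
\end{enumerate}
Start with a set $E$ of at least $L/(\gamma k)$ edges of one colour which have the same lane $i_0$ on level $j$. Put $J=\{i_0\}$ and $\varepsilon=1/(4k^2m')$. While some path contains the $i$-nodes of at least $\varepsilon|E|$ edges of $E$ for some $i\notin J$, add $i$ to $J$ and keep only those edges.

At the end $|E|\geq2m'$, and each edge leads to non-$J$ nodes of fewer than $k^2\varepsilon|E|$ edges. The graph of pairs violating (b) thus has average degree below $|E|/(2m')$. By Tur\'an's theorem it has an independent set of size $m'$. The pigeonhole principle gives (a) and (c).

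\emph{Step 2: source and target.}
Classify the $H$ sets by their colour, by $J$, by $\prec$, and by an ordering of $J$ along which $v$ is non-decreasing. Some class has more than $k$ members. A vector $v$ has at most $k$ entries, so by (a) two members $X,X'$ have different vectors $v,v'$. In particular $X$ and $X'$ are disjoint. Let $i^*$ be the first lane in the common ordering of $J$ where the vectors differ, and assume $v'_{i^*}<v_{i^*}$.

Let $K$ consist of the finite levels and of all nodes to which the $J$-nodes of $X\cup X'$ lead. It is closed under successors and is a union of at most $H+2k$ paths. By (b), a path contains non-$J$ nodes of at most one edge of $X$, and likewise for $X'$. After discarding at most $H+2k$ edges from each set, all their non-$J$ nodes lie outside $K$.

Each edge of $X$ leads to non-$J$ nodes of at most $k$ edges of $X'$, and $|X'|\geq m/2$. So there is $r\in X'$ whose non-$J$ nodes are reached from at most $2k$ edges of $X$. Discard these, and also the at most $k$ edges of $X$ with a non-$J$ node to which $r$ leads. Now $|X|\geq B(\gamma,s)$, and (b) and (c) hold for $X\cup\{r\}$.

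\emph{Step 3: a labelling.}
Label a node $u\notin K$ by the $\prec$-largest $i\notin J$ such that $(e,i)$ leads to $u$ for some $e\in X\cup\{r\}$. If there is none, use an extra least label. By (b) and (c), such a node $(e,i)$ has label $i$, and all its predecessors have smaller labels.

Cut $K$ into paths. A new path starts at each node which does not have exactly one predecessor in $K$, at the first node of each finite level, and at each $J$-node of $r$ and its successor. This gives at most $3H+6k$ paths, each inside one level. Wires between them go from a last node to a first node. Use these paths, in topological order, as active labels above the previous ones. There are at most $s$ labels in total.

\emph{Step 4: improving the levelling.}
Apply Lemma~\ref{lem:segment} to $X$. The edge $r$ is unchanged, since it has a refined colour of its own. Transfer the segment to $r$. The active labels are still paths, connected as before, so there is no cycle in $K$. Outside $K$ the labels still do not decrease along paths. They increase strictly on entering a non-$J$ node of one of the three new edges. So a cycle outside $K$ would avoid the new edges and would have existed before the transfer. The gluing is therefore acyclic.

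Give each node of $K$ the level of its label, and all other nodes level $\infty$. This is a levelling. Compared with $\sigma$, each $i\in J$ has moved at least one node from level $v_i$ to level $v'_i$. The lanes before $i^*$ change nothing. The lanes from $i^*$ on take nodes only from levels greater than $v'_{i^*}$, and level $v'_{i^*}$ gains a node. This contradicts the choice of $\sigma$.\qed
\end{proof}

\subsection{A NEXPTIME procedure for finite structures}\label{se:finite}

\begin{lemma}[Few pieces]\label{lem:few}
Let $P_1\uplus\cdots\uplus P_N\uplus R$ be solvable, with $\gamma$ colours, and let each $P_j$ have at most $W$ ports. Then there is a solvable union $P_{j_1}\uplus\cdots\uplus P_{j_N}\uplus R$ with at most $\kappa$ different indices, where $\kappa$ is exponential whenever $\gamma$ and $W$ are.
\end{lemma}
\begin{proof}
For a system $P$, let $F_P$ map a system $R'$ to the number of acyclic gluings of $P\uplus R'$. We first show that the functions $F_P$, for $P$ with at most $w$ ports, span a rational vector space of dimension at most $(w+1)^d$, where $d=2\gamma2^k$.

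Give a proper selection matched by a gluing the sign $(-1)^c$, where $c$ is the number of selected cycles. For a fixed gluing these signs add up to $1$ if it is acyclic, and to $0$ otherwise. Hence $F_P=\sum_SF_{P,S}$. Here $S$ ranges over the proper selections of $P$, and $F_{P,S}(R')$ sums the signs over all proper selections of $R'$ and all gluings which match both.

The \emph{profile} of $(P,S)$ counts the ports by colour, by kind (tail or head) and by selected set. There are at most $(w+1)^d$ profiles. If $(P,S)$ and $(P',S')$ have the same profile, identify their ports accordingly. Their selected wires then differ by a permutation $\pi$ of the selected entries. A permutation of $n$ points with $c$ cycles has sign $(-1)^{n-c}$. So corresponding terms differ by the factor $\mathrm{sgn}\,\pi$, and $F_{P',S'}=\pm F_{P,S}$. This proves the dimension bound.

For $z\in\mathbb N^N$ let $P^z$ consist of $z_j$ copies of each $P_j$. Take the lexicographically least $z$ with sum $N$ such that $P^z\uplus R$ is solvable, and let $\kappa$ be the size of its support. Consider the $0$--$1$ vectors $u\leq z$ with $\lfloor\kappa/2\rfloor$ ones. Their functions $F_{P^u}$ are linearly independent. Otherwise one of them is a combination of lexicographically smaller ones. Evaluating at $P^{z-u}\uplus R$ then shows that $P^{z-u+u'}\uplus R$ is solvable for some smaller $u'$, which contradicts the choice of $z$. Hence $2^\kappa/(\kappa+1)\leq(\kappa W+1)^d$, and $\kappa=O(d\log(d(W+1)))$.\qed
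\end{proof}

\begin{proposition}\label{prop:finite}
Whether a tile problem has a finite solution can be decided in nondeterministic exponential time. If it has one, then it has one with at most doubly exponentially many tiles.
\end{proposition}
\begin{proof}
Fold a finite solution, apply Lemma~\ref{lem:forest} to its new lanes, and refine. We get a reduced and injective core and exponentially many reduced and injective tiles $T_1,\ldots,T_g$. By Lemma~\ref{lem:fold}(2), every finite acyclic gluing of the core with copies of the $T_t$ is a solution of the original problem. Choose multiplicities $n_1,\ldots,n_g$ of least sum for which such a gluing exists. Let $n=\max_tn_t$. We may assume $n>0$.

For $0\leq x\leq1$, the union of $\lfloor xn_t\rfloor$ copies of each $T_t$ has imbalance at most $I$, where $I$ is $3g$ plus the number of ports of the core. Let $W$ be the exponential bound of Lemma~\ref{lem:close} for this $I$.

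\emph{Size.}
For $j=0,\ldots,n$ we build a residual system $P_j$ from the tiles for $x=j/n$. We obtain $P_{j+1}$ from $P_j$ by adding the missing tiles, of which there is at least one, and applying Lemma~\ref{lem:close}. Each $P_j$ has at most $W$ ports and is solvable together with the unused tiles and the core. If two of the $P_j$ were isomorphic, the tiles added between them could be omitted, contrary to minimality. There are at most doubly exponentially many systems with at most $W$ ports. So $n<2^\ell$ for an exponential $\ell$.

\emph{A grammar.}
A \emph{piece} is an acyclic partial gluing of tiles, which we represent by its residual system. We start afresh and proceed in stages $j=0,\ldots,\ell$. At stage $j$ there are $2^{\ell-j}$ pieces with the following properties.
\begin{itemize}
\item Each contains $\lfloor n_t/2^{\ell-j}\rfloor$ copies of each $T_t$ and has at most $W$ open ports.
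\item Together with the unused tiles and the core, they form a reduced, injective and solvable system.
\item At most $\kappa$ of them are different.
\end{itemize}
At stage $0$ the pieces are empty. To reach the next stage, pair up the pieces and add to each pair at most one copy of each $T_t$, so that the counts are correct. Enough unused tiles are available, since $2^i\lfloor n_t/2^i\rfloor\leq n_t$. Apply Lemma~\ref{lem:close} to each of these unions in turn. Then apply Lemma~\ref{lem:few}. All new pieces contain the same tiles, so replacing one by another does not affect the unused tiles. After stage $\ell$ we glue the single remaining piece and the core.

The resulting solution is described by at most $\ell\kappa+1$ rules. Each rule lists at most two earlier pieces, some tiles, and edges between their open ports. It has exponential size.

\emph{The algorithm} guesses such rules over the original tiles. It computes the residual systems bottom-up. It checks that they have at most $W$ ports, that no rule creates a cycle, that only the last rule uses the core, and that this rule leaves no port open. Every accepted guess unfolds into a finite solution.\qed
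\end{proof}

\subsection{A NEXPTIME procedure for arbitrary structures}\label{se:infinite}

In this subsection all tiles are folded. Lanes, wires and nodes are the new ones unless we call them old.

Let $\Rec$ be a set of non-core tiles in which every occurring colour occurs both on a tail and on a head. A \emph{tree} is a finite partial gluing of tiles from $\Rec$ whose tiles and edges form a tree. By (F2), a path in a tree never returns to a port it has passed. So attaching a tree to one open port creates no cycle.

A \emph{buffer} is a tree with a distinguished open port, its \emph{base}, which has the following property. If an old entry of the base is mapped to an exit, then the old path from it returns to an old exit of the base with the same image.

The \emph{type} of a lane is the pair of its colour and the lane itself. The \emph{type graph} has the types of $\Rec$ as vertices. It has an arc $\theta\to\theta'$ for each wire in $\Rec$ from an entry of type $\theta$ to an exit of type $\theta'$. A non-empty walk in this graph defines a row of tiles, called a \emph{chain}. A type is \emph{final} if some unwired entry in $\Rec$ has this type. A \emph{trap} is a strongly connected component which no arc leaves and which has no final type. Every type reaches a final type or a trap.

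Let $\Theta$ be a trap. It is \emph{tight} if, in $\Rec$, every exit with type in $\Theta$ has a wire from an entry with type in $\Theta$. It is \emph{branching} if some such exit has two such wires. A \emph{$\Theta$-chain} is a chain whose walk stays in $\Theta$.

For $\theta\in\Theta$, the \emph{bundle} $\bun(\theta)$ is the set of lanes of the colour of $\theta$ which run, in either direction, through the whole of every $\Theta$-chain ending in $\theta$. It contains the lane of $\theta$. By (F2), the tile of an arc $\theta\to\theta'$ in $\Theta$ maps $\bun(\theta')$ injectively into $\bun(\theta)$. Since $\Theta$ is strongly connected, these maps are bijections. So when a chain is prolonged backwards, a lane outside the bundle stays outside, and a suitable prolongation makes it drop out. Hence any two types of $\Theta$ are joined by a \emph{clean} $\Theta$-chain, through which only the bundle runs.

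In a partial gluing, a node or an end is \emph{grounded} if the path from it stops at an unwired entry. A \emph{supply} for $\Theta$ is an open port with an entry of type $\theta\in\Theta$ whose ends in $\bun(\theta)$ are all grounded entries. If a $\Theta$-chain ending in $\theta$ is attached to it, the first port of the chain is again a supply.

\begin{definition}[Seeds]
A \emph{seed} consists of a set $\Rec$ as above and a finite acyclic partial gluing $P$ with exactly one core. The open ports of $P$ must have colours from $\Rec$, and:
\begin{description}
\item[(S1)] Every tail and every head with a colour from $\Rec$ can be glued to the base of some buffer.
\item[(S2)] In $P$, all exits of tiles outside $\Rec$ are grounded.
\item[(S3)] Every trap has a supply in $P$. The non-tight traps have supplies on pairwise different ports.
\item[(S4)] Every non-tight trap $\Theta$ is branching, and some buffer contains a $\Theta$-chain from one of its open ports to its base.
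\end{description}
\end{definition}

\begin{lemma}\label{lem:grow}
A tile problem with a seed has a solution.
\end{lemma}
\begin{proof}
We extend $P$ by tiles from $\Rec$, keeping it a seed. Condition (S2) clearly persists. So does the existence of a supply for a tight trap $\Theta$. Indeed, if a supply gets glued, trace its entry backwards along wires within $\Theta$. Each exit on the way is new or was not grounded before, so it lies in a tile from $\Rec$, and tightness lets us continue. As there is no cycle, we stop at an open port, and this port is a supply.

We work in rounds, each of which treats one node $u$. Every node is treated in some round.
\begin{enumerate}
\item Attach to the supply of each non-tight trap a tree which has three supplies for this trap. To build it, use chains to pass twice through a branching tile. The two entries of such a tile lie on different ports by (F2).
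\item If $u$ is not grounded, its path stops at an open exit. Attach a row of tiles, if necessary, which either grounds $u$ or leads it to an open exit whose type lies in a trap $\Theta$. In the second case let $p$ be the port of this exit and let $q$ be a supply for $\Theta$.

If $p=q$, attach a clean chain to $q$. The exit is not in the bundle. So the path from $u$ now stops at a port other than the new supply, still with a type in $\Theta$. We may thus assume $p\neq q$.

Join $p$ to $q$ by a clean $\Theta$-chain. This grounds $u$. A new cycle would have to run through the whole chain, hence along the bundle, but the bundle is grounded at $q$.
\item Step 2 used at most two of the ports present after step 1. So each non-tight trap still has one of its three supplies. Extend it by a chain so that the buffer of (S4) fits, and call the current partial gluing $P^-$. Attach buffers to all open ports of $P^-$, using those of (S4) at these supplies. This restores (S3).
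\end{enumerate}
In the limit every port is glued and every node is grounded. By Lemma~\ref{lem:fold}(2) the old nodes form no cycle. Suppose there is an infinite old path. It is mapped into one tree of the block graph. Choose a round in which $P^-$ contains the path from its first block to the root. Let $A$ be the finite set of blocks connected to this root within $P^-$.

The old path repeats no node, so it leaves $A$ for a last time. It does so through an open port of $P^-$. It also does so against the direction of its image, because every block of $A$ has its path to the root inside $A$. The buffer at this port returns it to $A$, a contradiction.\qed
\end{proof}

\begin{lemma}\label{lem:seed}
A tile problem with a solution has a seed.
\end{lemma}
\begin{proof}
Fold the solution by Lemma~\ref{lem:fold}(1). Let $\Rec$ be the set of tiles which occur infinitely often, and call the other tiles \emph{rare}. Each colour of $\Rec$ has infinitely many edges, so it occurs in $\Rec$ on a tail and on a head. An edge is \emph{late} if it touches no rare tile and no path from an exit of a rare tile. All but finitely many edges are late.

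\emph{Buffers.}
Let $p$ be a port of a late edge. Unravel the solution into a tree of tiles, starting with the tile of $p$ and moving away from the edge. Consider an old path which enters at $p$ against the direction of its image. It ends in the root of its tree of blocks, so it crosses that image again. Until then it performs a closed walk in the subtree of blocks behind the image. By (F2) this walk lifts to the unravelling and does not cross $p$ earlier. It meets no rare tile, since the edge is late. The tile of $p$ and the tiles visited by these lifted walks form a buffer with base $p$. This proves (S1).

\emph{Rays.}
For a trap $\Theta$, consider the nodes with types in $\Theta$, joined by the wires of tiles from $\Rec$. They form an infinite, finitely branching forest. It has finitely many roots, since every root enters a rare tile. By K\"onig's lemma it contains an infinite backward path, the \emph{ray} of $\Theta$.

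If $\Theta$ is not tight, the forest has infinitely many leaves and hence infinitely many branchings. We then choose a ray with infinitely many branchings on it. In this case $\Theta$ is branching, and the buffer at a late edge of the ray contains a lifted part of the ray as a chain to its base. This proves (S4).

The bundle runs along the whole ray. All its lanes have the direction of the ray's lane, since otherwise there would be an infinite forward path.

\emph{The finite part.}
Take a finite set $U$ of tiles with all edges between them. Choose it so that it contains the rare tiles, their neighbours and the first edge of each ray. It must also contain all paths which start at these edges or at exits of rare tiles. Then (S2) holds.

Each ray, followed backwards, first leaves $U$ at an open port. Attach there an unravelled copy of a long part of the rest of the ray. Rays leaving through the same port share tiles until they diverge. The port where a lifted ray leaves the resulting partial gluing $P$ is a supply. So is every open port at which another entry of the trap joins the lifted ray.

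Let $t$ be the number of traps. For each non-tight trap we include $2t$ branchings of its ray. The other rays occupy fewer than $t$ of the corresponding side ports. So the trap has at least $t$ supplies, and (S3) follows.\qed
\end{proof}

\begin{proposition}\label{prop:infinite}
Whether a tile problem has a solution can be decided in nondeterministic exponential time.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:grow} and~\ref{lem:seed} we look for a seed. Guess $\Rec$ and compute the traps. Compute the bundles as a greatest fixed point on pairs of a type and a lane. The buffers in (S1) and (S4) are found by non-emptiness tests for tree automata with exponentially many states. A state describes the top port of a subtree, the old entries which return and their old exits, and the exits reached by a $\Theta$-chain from an open port.

The existence of $P$ is an instance of Proposition~\ref{prop:finite}. Use the folded tiles with their new lanes, and add to each lane a flag meaning ``grounded''. Admit only tiles in which flagged entries are wired to flagged exits or are unwired. In tiles outside $\Rec$ all exits must be flagged. Represent open ports by \emph{caps}, which are one-port tiles with a colour from $\Rec$, no wires and no flagged entry.

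Guess the folded and flagged core. Guess also the caps of the supplies, different ones for different non-tight traps, whose bundle ends must be flagged exits. Add these caps to the core. In a finite solution every flagged node is grounded outside the caps, so deleting the caps gives $P$ with (S2) and (S3). Conversely, such a $P$ gives a finite solution if we flag its grounded ends.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:main}]
The upper bounds in (1) follow from Lemma~\ref{lem:tiles} and Propositions~\ref{prop:finite} and~\ref{prop:infinite}. Both problems are NEXPTIME-hard already for $\ALCQIO$, by the reduction from exponential torus tiling in~\cite{Tobies}. Statement (2) follows since $\Creg$ is closed under Boolean operations. Statement (3) follows from Lemma~\ref{lem:tiles} and Proposition~\ref{prop:finite}.\qed
\end{proof}

In particular, finite satisfiability and finite non-implication in $\Creg$ reduce in polynomial time to finite satisfiability in $\ALCQIO$, as is the case for $\LRe$. Unlike the translation in~\cite{KSVZ}, this reduction is the generic one.

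\subsection{Finding segments}\label{se:proof}

It remains to prove Lemma~\ref{lem:segment}. We work in the refinement, and we split its colours further according to membership in $X$. There are now at most $\Gamma=2\gamma s^k$ colours. Some colour $c$ consists of $m\geq|X|/s^k$ edges of $X$. Put
\[
\rho=2(2kD)^k,\qquad n_0=64k^2D^2\Gamma^2,\qquad
B(\gamma,s)=s^k\big(4n_0+4(s+kn_0)^k\rho^k\big).
\]
A \emph{box} in an acyclic gluing is a set $A$ of edges of colour $c$ together with pairwise disjoint paths $I_i$ of active nodes, one for each active lane $i$, such that $(a,i)$ lies on $I_i$ for all $a\in A$.

\begin{lemma}\label{lem:box}
Some acyclic gluing has a box with at least $2\rho^k$ edges.
\end{lemma}
\begin{proof}
We close edges one at a time, keeping the residual system reduced and solvable. The active ends, linked by wires and by closed nodes, form disjoint paths, which we call \emph{strands}. A closed edge of colour $c$ is \emph{good} as long as its active nodes lie on different strands. Two open ends of one strand are joined by a residual wire. So if we only close pairs which are not near, every edge of colour $c$ is good just after it has been closed.

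Closing a pair $(t,h)$ can spoil a good edge only if both $t$ and $h$ carry an open end of one of its strands. Thus each good edge can be spoiled by at most $4k^2$ pairs.

Suppose $n>n_0$ edges remain to be closed. Take a colour with $\nu\geq n/\Gamma$ of them. Call a pair of a tail and a head of this colour \emph{bad} if it is near, or if it spoils more than $16k^2D^2m/\nu^2$ good edges. There are at most $4k^2\nu\leq\nu^2/(4D^2)$ near pairs, and at most $\nu^2/(4D^2)$ pairs of the second kind.

Fix an acyclic gluing of the residual system, and choose $D$ of its $\nu$ edges of this colour at random. The expected number of bad pairs $(t_e,h_{e'})$ with different chosen edges $e,e'$ is at most $1/2$. So for some choice there is none. By Lemma~\ref{lem:exchange}, some acyclic gluing contains a pair which is not bad. We close this pair.

Stop when at most $n_0$ edges remain. The number of spoiled edges is at most
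\[
\sum_{n>n_0}16k^2D^2\Gamma^2m/n^2\leq m/4 .
\]
So at least $m-n_0-m/4\geq m/2$ edges are good. Each strand stops at an open exit or at the last entry of an active label, so there are at most $s+kn_0$ strands. Hence at least $2\rho^k$ good edges agree, lane by lane, on their strands. They form a box in any acyclic completion.\qed
\end{proof}

We read each path $I_i$ of a box in the direction in which lane $i$ crosses edges from tail to head. Suppose the heads of $A$ are permuted and the gluing stays acyclic. The parts of $I_i$ are then reconnected only among themselves. So they form one path with the same ends, and we again have a box.

\begin{lemma}\label{lem:align}
If a box has $2\rho^j$ edges, then their heads can be permuted, keeping the gluing acyclic, so that some edge precedes some other edge in each of the first $j$ active lanes.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Let $|A|=2\rho^{j+1}$. Cut each $I_i$ into $2kD$ subpaths with equally many nodes of $A$. A \emph{cell} is a choice of one subpath for each active lane. We greedily choose $D$ cells with pairwise disjoint subpaths. At most $|A|/2$ edges have a node on a subpath of an earlier cell. So some cell disjoint from the earlier ones contains $|A|/(2(2kD)^k)=2\rho^j$ edges.

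Apply the induction hypothesis in each cell. This does not affect the other cells. We get edges $a_l,a'_l$ for $1\leq l\leq D$, with $a_l$ before $a'_l$ in the first $j$ lanes. If some $a_l$ also precedes $a'_l$ in lane $j+1$, we are done.

Otherwise apply Lemma~\ref{lem:exchange} to $a'_1,\ldots,a'_D$. It yields edges $e_l=(t_{a'_l},h_{a'_{\alpha(l)}})$ with $\alpha$ not the identity. In the first $j$ lanes, the stretch from $a_l$ to $t_{a'_l}$ is untouched, so $a_l$ precedes $e_l$. In lane $j+1$, the stretch from $h_{a'_l}$ to $a_l$ is untouched. So $a_l$ follows $e_{\alpha^{-1}(l)}$, with none of $e_1,\ldots,e_D$ in between.

Take a non-trivial cycle of $\alpha$, and choose $l$ on it so that $e_l$ comes last in lane $j+1$ among the edges of this cycle. Then $e_{\alpha^{-1}(l)}$ precedes $e_l$ in that lane, and hence so does $a_l$.\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:segment}]
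Apply Lemma~\ref{lem:align}, with $j$ the number of active lanes, to $2\rho^j$ edges of the box from Lemma~\ref{lem:box}. The two resulting edges form a segment, because the paths $I_i$ are disjoint. Their ports have colour $c$, so they belong to edges of $X$.\qed
\end{proof}

\appendix

\section{From $\Creg$ to tile problems}\label{app:tiles}

We prove Lemma~\ref{lem:tiles} in four steps.

\paragraph{Normal form.}
We replace subformulae of $\varphi$ by fresh unary predicates, innermost first. A subformula $\exists^{\geq n}y\,\psi$ is replaced by $U(x)$. With a fresh predicate $f$, we add the axioms $f(x,y)\to\psi$ and $\psi\land\neg U(x)\to f(x,y)$, and
\begin{equation}\label{eq:count}
\forall x\,\big(\exists^{\leq n}y\,f(x,y)\land(U(x)\leftrightarrow\exists^{=n}y\,f(x,y))\big).
\end{equation}
For a subformula $\langle\Aut\rangle(x)$ we introduce predicates $P_q,U_q,f_q,R_{qq'}$ for all states $q,q'$. We replace the subformula by $P_{q_0}(x)$, where $q_0$ is the initial state, and add these axioms:
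\begin{itemize}
\item $P_q(x)$ if $q$ is accepting, and $P_q(x)\to U_q(x)$ otherwise;
\item $\psi(x,y)\land P_{q'}(y)\to P_q(x)$ for each transition $(q,\psi,q')$;
\item $R_{qq'}(x,y)$ implies $P_{q'}(y)$ and the label of some transition from $q$ to $q'$;
\item $f_q$ is the disjoint union of the $R_{qq'}$, and (\ref{eq:count}) holds for $f_q$ and $U_q$ with $n=1$.
\end{itemize}
We obtain a sentence $\Psi$ of polynomial size. It is the conjunction of $\forall x\forall y\,\chi$, with $\chi$ quantifier-free, and of sentences of the form (\ref{eq:count}).

Let $Q$ be the disjoint union of all state sets. The \emph{state graph} of a model of $\Psi$ has an arc $(a,q)\to(b,q')$ whenever $R_{qq'}(a,b)$ holds. Its out-degree is at most one. Call the model \emph{terminating} if this graph has no infinite path. In that case $P_q(a)$ holds exactly when an accepting run starts at $(a,q)$, so the model satisfies $\varphi$. Conversely, a model of $\varphi$ expands to a terminating model of $\Psi$ if the arcs are chosen as first steps of shortest accepting runs. By the L\"owenheim--Skolem theorem for $\Psi$, it suffices to consider countable models.

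\paragraph{Bounding the degree.}
As usual, $1$-types and $2$-types are the atomic descriptions of elements and of pairs of distinct elements. Say that $a$ \emph{points to} $b\neq a$ if $f(a,b)$ holds for some $f$ from (\ref{eq:count}). Two elements are \emph{linked} if one points to the other. An element points to at most $C$ others, where $C$ is the sum of the bounds in (\ref{eq:count}).

Take a terminating model. Choose a set $Z$ of \emph{hubs} which contains $2C+2$ elements of each $1$-type, or all of them if there are fewer. Let $Z'$ consist of $Z$ and the elements to which hubs point. Both sets have exponential size. Call a pair $(a,b)$ \emph{movable} if the following hold:
\begin{itemize}
\item $a\notin Z'$ and $b\notin Z$;
\item $a$ points to $b$, and $b$ does not point to $a$;
\item no path starting in $Z\times Q$ has an arc from $\{a\}\times Q$ to $\{b\}\times Q$.
\end{itemize}
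For each movable pair choose a hub $z$ with the $1$-type of $b$ to which $a$ does not point. For a fixed $a$, use different hubs for different $b$. Swap the $2$-types of $(a,b)$ and $(a,z)$.

These swaps concern different pairs and preserve $\Psi$. The paths from $Z\times Q$ are unchanged, and all new arcs end in $Z\times Q$. So the model is still terminating. Every non-hub is now linked to at most $\Delta=C+|Z'|+|Z||Q|^2$ elements.

Give the non-hubs \emph{names} from $\{1,\ldots,\Delta^2+1\}$, so that names differ at distance one or two in the graph of links between non-hubs. The \emph{depth} of a vertex of the state graph is the number of vertices of $Z\times Q$ on the path from it, including itself.

\paragraph{Stars.}
The \emph{record} of a non-hub $a$ consists of its $1$-type, its name and the depths of the vertices $(a,q)$. A \emph{star} consists of such a record and a number of \emph{slots}. For each hub, a slot gives the $2$-type of $a$ with that hub. For each name other than that of $a$, a slot is either empty or gives the record of a linked non-hub with that name and the $2$-type of the pair. We require that:
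\begin{itemize}
\item $\chi$ holds for all these pairs, in both orders, and for $(a,a)$;
\item the sentences (\ref{eq:count}) hold at $a$;
\item the $1$-type of $a$ has $2C+2$ hubs;
\item the arcs inside $\{a\}\times Q$ form no cycle, and depth does not increase along arcs starting in $\{a\}\times Q$.
\end{itemize}
The procedure guesses the structure on $Z$, the depths on $Z\times Q$, and the stars of $Z'\setminus Z$. It checks $\chi$ on $Z$ and (\ref{eq:count}) at the hubs. It also checks that depth strictly decreases along arcs starting in $Z\times Q$. In all other stars, no hub may point to $a$.

Each occupied name slot of a star is a port. Its colour consists of the two records and the $2$-type, ordered by name, and the side with the smaller name is the tail. The lanes are the arcs of the state graph between the two elements, so $k\leq2|Q|$. An entry arriving at $(a,q)$ is wired to the exit by which the path from $(a,q)$ first leaves $\{a\}\times Q$, provided that it goes to a non-hub. Otherwise it is unwired. The core is the union of the guessed stars.

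The model above gives a gluing of stars without infinite paths. Conversely, take such a gluing. The names exclude loops and double edges, so it assigns consistent $2$-types to the glued pairs. Any other pair of non-hubs receives the $2$-type of an unlinked pair of hubs with the same $1$-types. Such a pair exists, since each of the two $1$-types has $2C+2$ hubs and each hub points to at most $C$ elements. The resulting structure satisfies $\Psi$. By the depth conditions, an infinite path of its state graph would eventually avoid the hubs, and would give an infinite path in the gluing. So the structure is terminating.

\paragraph{Small tiles.}
Finally we cut each star outside the core into a row with one tile for each slot. The colour of the edge between consecutive tiles lists the record, the position in the row, and the number of $f$-successors counted so far for each $f$. For each $q$ it also lists the slot, if any, through which the path from $(a,q)$ leaves to a non-hub. For each such $q$ the edge has a lane, directed towards that slot.

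Each tile checks the conditions on its own slot and wires its entries along these lanes. The last tile checks the counts. These data have polynomial length, so there are exponentially many tiles, each with at most three ports. In any gluing the rows form stars with the intended wires. This proves Lemma~\ref{lem:tiles}.\qed

\section{Proof of Lemma~\ref{lem:fold}}\label{app:fold}

(1) Start with the old lanes. Let each exit form a block with the entries wired to it, and let each unwired entry form a block by itself. Since there is no infinite path, the block graph is a forest. Each of its trees has exactly one block without an exit, its root.

Now ignore directions. Whenever two nodes of one edge have their ends on one port in the same block, identify these nodes and merge the blocks of their other ends. This turns a tree into a tree. Each tile changes only finitely often, so a fair sequence of such steps has a limit. The limit is a forest, since a cycle would already be present at a finite stage.

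Direct each tree towards the image of its root. This defines the new lanes and wires, and (F2) holds. Choose a linear order on all old nodes in which each node precedes its successor, and order the old ends of each tile accordingly. Record the order and the identifications of each edge in its new colour. Then (F1) and (F3) hold, and old paths end in the roots.

(2) Suppose the old nodes form a cycle. By (F3) there is then a cyclic sequence $u_1,\ldots,u_m$ of old nodes with the following property: the entry of $u_j$ and the exit of $u_{j+1}$ are mapped into one block, and the former is smaller than the latter. Take a shortest such sequence.

Its image is a closed walk in a forest. So $m\geq2$, and some consecutive nodes $u_j,u_{j+1}$ cross the same new node in opposite directions. They belong to the same edge. By (F1), the lane of $u_j$ is smaller than the lane of $u_{j+1}$ on both of its ports. If $m=2$, the reverse inequality holds as well, which is impossible. Otherwise
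\[
\mathit{entry}(u_{j-1})<\mathit{exit}(u_j)<\mathit{entry}(u_{j+1})<\mathit{exit}(u_{j+2}),
\]
and these four ends are mapped into one block. Deleting $u_j$ and $u_{j+1}$ gives a shorter sequence, a contradiction.\qed

\end{document}
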